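# A short proof of the linearized Boltzmann limit for hard spheres at equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bodineau, Gallagher, Saint-Raymond and Simonella proved that, in the Boltzmann–Grad limit, the equilibrium covariance of a hard-sphere gas is governed by the linearized Boltzmann equation for all times. We give a short, self-contained proof. It compares the true dynamics with and without one or two added particles, and uses only the first BBGKY equation. It needs no Duhamel series, cumulants, conditioning of the initial data or bound on the number of recollisions. It covers every dimension $d\ge2$, gives a power of the diameter as the rate at each fixed time, and reaches times of order $\log|\log\varepsilon|$.

## 1. Introduction

### 1.1 The theorem

Let $d\ge2$, $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $\mathbb X=\mathbb T^d\times\mathbb R^d$, with points $z=(x,v)$. Put
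$$M(v)=(2\pi)^{-d/2}e^{-|v|^2/2},\qquad dm=M(v)\,dx\,dv,\qquad \mu=\varepsilon^{1-d}.$$
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2_M=L^2(m)$.

A *configuration* is a finite subset of $\mathbb X$. It is *admissible* if its positions are at mutual distance at least $\varepsilon$. Define a measure $\lambda$ on configurations by
$$\int f\,d\lambda=\sum_{n\ge0}\frac{\mu^n}{n!}\int f(\{z_1,\dots,z_n\})\,dm^{\otimes n}.$$
The grand canonical Gibbs measure $\mathbb P$ is the normalized restriction of $\lambda$ to admissible configurations. The letter $\omega$ denotes a configuration with law $\mathbb P$.

Let $T_t$ be the hard-sphere flow. Particles move freely until two of them are at positions $x$ and $x+\varepsilon\nu$, with $\nu\in\mathbb S^{d-1}$. Their velocities $v_1,v_2$ are then replaced by
$$v_1'=v_1+b\nu,\qquad v_2'=v_2-b\nu,\qquad\text{where } b=(v_2-v_1)\cdot\nu .$$
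For $h\in L^2_M$ put
$$F^h_t(\omega)=\sum_{z\in T_t\omega}h(z)-\mathbb E\sum_{z\in\omega}h(z).$$
The fluctuation field is $\zeta_t^\varepsilon(h)=\mu^{-1/2}F_t^h$, and its covariance is
$$\operatorname{Cov}_\varepsilon(t,g,h)=\mathbb E\big[\zeta_0^\varepsilon(g)\,\zeta_t^\varepsilon(h)\big].$$
The linearized Boltzmann operator is $\mathcal L=-v\cdot\nabla_x+L$, where
$$Lg(x,v_1)=\int_{\mathbb R^d\times\mathbb S^{d-1}} b_+\big[g(x,v_1')+g(x,v_2')-g(x,v_1)-g(x,v_2)\big]M(v_2)\,dv_2\,d\nu .$$
The solution of the linearized Boltzmann equation with initial datum $g$ is $e^{t\mathcal L}g$.

**Theorem.** *Let $d\ge2$. There are constants $c_0,C_0,\varepsilon_0>0$, depending only on $d$, with the following properties.*

**(a)** *For all $g,h\in L^2_M$,*
$$\lim_{\varepsilon\to0}\ \sup_{0\le t\le c_0\log|\log\varepsilon|}\big|\operatorname{Cov}_\varepsilon(t,g,h)-\langle e^{t\mathcal L}g,h\rangle\big|=0 .$$

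**(b)** *Suppose that $|h|\le1$ and that $h$ is $1$-Lipschitz in $x$. Then for all $g\in L^2_M$, $t\ge0$ and $\varepsilon\le\varepsilon_0$,*
$$\big|\operatorname{Cov}_\varepsilon(t,g,h)-\langle e^{t\mathcal L}g,h\rangle\big|\le\Gamma\,\varepsilon^{1/\Gamma}\,\|g\|,\qquad \Gamma=C_0e^{C_0t}.$$

### 1.2 Previous results

Van Beijeren, Lanford, Lebowitz and Spohn [2] proved the convergence for short times, using Lanford's method [11]. Bodineau, Gallagher and Saint-Raymond [4] reached all times for $d=2$, in the canonical ensemble.

For $d\ge3$, convergence at every fixed time is the main theorem (Theorem 1.1) of Bodineau, Gallagher, Saint-Raymond and Simonella [5]. They also note that $t=o((\log|\log\varepsilon|)^{1/4})$ is allowed. Their proof expands the BBGKY hierarchy in pseudo-trajectories and prunes the expansion on two time scales. It controls the remainders by $L^2$ duality, cluster expansions, a conditioning of the initial data, geometric recollision estimates, and a uniform bound from billiard theory on the number of collisions of finitely many spheres.

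Le Bihan [13] removed the billiard bound, at the price of a second conditioning and a dynamical cumulant expansion. His estimate allows $t=o((\log|\log\varepsilon|)^{1/3})$, and at fixed time it gives an error of order $(\log|\log\varepsilon|)^{-1/2}$. The proofs in [5] and [13] are the simplest I know of. Each paper has more than fifty pages.

Other work addresses harder questions. The Gaussian limit of the equilibrium field is proved in [7]. Deng, Hani and Ma [9] derived the nonlinear Boltzmann equation for long times. The preprint [15] builds on their estimates to obtain non-equilibrium fluctuations in $\mathbb R^3$. We neither use nor reprove these results.

### 1.3 What is new

The main contribution is the proof. Part (a) contains Theorem 1.1 of [5]. The time range in (a) and the rate in (b) improve on those just quoted and require no separate argument.

The covariance equals $\langle g,u_t\rangle$, where $u_t(z)$ is essentially the mean response of $F_t^h$ to adding a particle at $z$ at time $0$. The first BBGKY equation expresses $\partial_tu_t$ through the response to adding two particles that have just collided. If this response is the sum of the two individual responses, the equation is the adjoint linearized Boltzmann equation.

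An added particle disturbs a *cloud* of other particles. For a given $\omega$, the two responses add exactly unless the two clouds meet. We therefore need two estimates.

1. **Clouds are small (Section 3).** By invariance of $\mathbb P$, the particles that a cloud recruits in successive time steps can be counted as if they were fresh samples from $\lambda$. The change of variables involved is the true flow, so it is injective however many recollisions occur.
2. **Two clouds rarely meet (Section 4).** We average over Galilean boosts of one whole cloud. Recollisions inside a cloud are never examined.

Undisturbed particles cancel before any expectation is taken. What remains is to bound probabilities of events, so the $L^2$ cancellation estimates of [5, 13] are not needed.

Several ideas are borrowed. The use of the invariant measure for long-time bounds goes back to [2], and geometrically growing thresholds come from the pruning argument of [3]. Lemma 1 adapts the integration over rigid translations of clusters used in [5, 6]. The insertion formula (2) and add-one-point differences are standard for point processes [12, 14]. Duerinckx [10] used differences with respect to initial data to estimate correlations in mean-field dynamics.

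The only result on hard spheres that we use without proof is Alexander's theorem on the existence of the flow.

## 2. Preliminaries

The constants $C,c>0$ depend only on $d$, and $\varepsilon$ is small in terms of $d$. Particles keep their identity as they move. The *state* of a particle is its position and velocity, and velocities are right-continuous in time. We write $\omega\cup z$ for $\omega\cup\{z\}$, and
$$\Delta_zF(\omega)=F(\omega\cup z)-F(\omega).$$

**The flow.** Call a motion *regular* if its collisions are not grazing, involve one pair at a time, and do not accumulate. Alexander's theorem ([1]; see [8, Chapter 4]) states that almost every admissible $n$-particle configuration has a regular motion for all times, and that $T_t$ is invertible and preserves Lebesgue measure. The flow also conserves the *weight*
$$w(Y)=\sum_{(x,v)\in Y}(1+|v|^2).$$
Hence it preserves $m^{\otimes n}$ on admissible configurations, and it preserves $\mathbb P$.

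We follow a motion only while it is regular, and statements about its positions and collisions refer to that time interval. A non-admissible configuration has no motion. We often use the fact that a set of particles which does not collide with the others during a time interval moves as it would alone.

**Insertion.** For $B\subset\mathbb T^d$, let $\chi_B(\omega)$ be the indicator that no particle of $\omega$ has its position in $B$. For $z=(x,v)$ put $\chi_z=\chi_{B(x,\varepsilon)}$, where $B(x,r)$ is the open ball. For a configuration $R$ put $\chi_R=\prod_{z\in R}\chi_z$.

For $f\ge0$, the definition of $\lambda$ and the binomial formula give
$$\int\sum_{Y'\subset Y}f(Y',Y\setminus Y')\,d\lambda(Y)=\iint f\,d\lambda\,d\lambda.\tag{1}$$
Since subsets of admissible configurations are admissible, it follows that
$$\mathbb E\sum_{z\in\omega}f(z,\omega)=\mu\int\mathbb E\big[\chi_z\,f(z,\omega\cup z)\big]\,dm(z),\tag{2}$$
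$$\mathbb E\sum_{Y\subset\omega}f(Y)\le\int f\,d\lambda.\tag{3}$$
In particular, $\mathbb P(\chi_z=0)\le C\mu\varepsilon^d=C\varepsilon$.

**Collision flux.** An *outgoing pair* is a pair $R=(z_1,z_2)$ with $z_1=(x,v_1)$, $z_2=(x+\varepsilon\nu,v_2)$ and $b>0$. We give outgoing pairs the finite measure
$$d\sigma=\mathbf 1_{b>0}\,M(v_1)M(v_2)\,dx\,dv_1\,dv_2\,d\nu .$$
The classical flux formula is
$$\mathbb E\sum_{(s,R)}f(s,R,T_s\omega)=\mu\int_0^t\!\!\int b\;\mathbb E\big[\chi_R\,f(s,R,\omega\cup R)\big]\,d\sigma(R)\,ds.\tag{4}$$
The sum runs over the collision times $s\in(0,t]$ and over both orderings $R$ of the two states just after the collision.

**The semigroup.** The operator $\mathcal L$ generates a strongly continuous contraction semigroup on $L^2_M$, and $C^1_c(\mathbb X)$ is a core. This is also classical. The appendix recalls the proofs of this fact and of (4) in every dimension $d\geq 2$.

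## 3. An added particle disturbs few others

### 3.1 One time step

Let $A^1,\dots,A^q$, with $q\le4$, be configurations whose particles we call *old*. Let $Y$ be a configuration of *new* particles. Run each of the $q$ systems $A^i\cup Y$ on its own.

We say that $Y$ is *$\theta$-attached* to $(A^i)$ if every new particle is joined to an old particle by a chain of collisions occurring in $(0,\theta]$. The links of a chain may come from different systems and need not be in chronological order. The empty configuration is always attached.

**Lemma 1.** *There is $\tau\in(0,1]$, depending only on $d$, with the following property. If $0<\theta\le\tau$ and $w(A^i)\le W$ for all $i$, then*
$$\int_{Y\ne\emptyset}\mathbf 1\{Y\text{ is }\theta\text{-attached}\}\,e^{w(Y)/4}\,d\lambda(Y)\le\frac\theta\tau\,e^{W/16}.$$

*Proof.* Fix the number $n\ge1$ of new particles and their velocities. Put
$$U=W+w(Y),\qquad \kappa=8|\mathbb S^{d-1}|\,\varepsilon^{d-1}U^2 .$$
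We first bound the volume of the set of positions for which $Y$ is attached.

Divide the particles into groups $G_0,\dots,G_r$, where $G_0$ contains all the old particles and $G_1,\dots,G_r$ are nonempty. Fix reference positions for the new particles. Then translate each $G_j$ by $y_j\in\mathbb T^d$, with $y_0=0$.

*Claim. For $0\le s\le\theta$, the set of $(y_1,\dots,y_r)$ for which $Y$ is $\theta$-attached, and no two groups collide before time $s$ in any system, has volume at most $(\kappa(\theta-s))^r/r!$.*

We use induction on $r$. The case $r=0$ is trivial. If $r\ge1$, attachment forces a collision between two different groups. Suppose that the first one occurs at time $s'\in[s,\theta]$, in system $i$, between particles $a\in G_j$ and $a'\in G_l$, where $l<j$.

Until time $s'$, each group moves in system $i$ as it would alone. Let $(x_a,v_a)(\cdot)$ and $(x_{a'},v_{a'})(\cdot)$ denote these isolated motions before translation. They do not depend on the $y$'s, and
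$$y_j-y_l=x_{a'}(s')-x_a(s')+\varepsilon\nu\qquad\text{for some }\nu\in\mathbb S^{d-1}.$$
The right side is a Lipschitz function of $(s',\nu)$, with Jacobian at most $\varepsilon^{d-1}|v_a(s')-v_{a'}(s')|$.

Fixing $(s',\nu)$ fixes $y_j-y_l$, so we may merge $G_j$ into $G_l$. By induction, the remaining $r-1$ translations lie in a set of volume at most $(\kappa(\theta-s'))^{r-1}/(r-1)!$.

Each system has at most $U$ particles. Since each isolated group conserves its weight, the speeds of these particles sum to at most $U$. Hence
$$\sum_{i,a,a'}|v_a(s')-v_{a'}(s')|\le8U^2.$$
By the area formula, the volume in the claim is at most
$$\int_s^\theta\kappa\,\frac{(\kappa(\theta-s'))^{r-1}}{(r-1)!}\,ds'=\frac{(\kappa(\theta-s))^r}{r!}.$$
This proves the claim.

Apply it with $s=0$ and with each new particle in its own group, so that $r=n$. Since $\mu\varepsilon^{d-1}=1$ and $U^n/n!\le32^ne^{U/32}$,
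$$\frac{\mu^n}{n!}\cdot\frac{(\kappa\theta)^n}{n!}\le(C\theta)^n\,e^{W/16}\,e^{w(Y)/16}.$$
Multiply by $e^{w(Y)/4}$ and integrate the velocities against $M^{\otimes n}$. Because $\frac14+\frac1{16}<\frac12$, the result is at most $(C_1\theta)^ne^{W/16}$ for some $C_1=C_1(d)\ge1$. Take $\tau=1/(2C_1)$ and sum over $n\ge1$. ∎

Fix this $\tau$ from now on; it does not depend on $\varepsilon$ or on the final time. "Attached" means $\tau$-attached. Adding the term $Y=\emptyset$ gives
$$\int\mathbf 1\{Y\text{ is attached}\}\,e^{w(Y)/4}\,d\lambda(Y)\le2e^{W/16}.\tag{5}$$
Put $t_k=k\tau$, and call $(t_{k-1},t_k]$ *step $k$*.

### 3.2 Recruited particles can be treated as fresh

We say that $\omega$ *realizes* a sequence of configurations $(Y_1,\dots,Y_k)$ if there are sets $\emptyset=P_0\subset P_1\subset\dots\subset P_k$ of particles of $\omega$ such that:

- for $j\le k$, the states of $P_j\setminus P_{j-1}$ at time $t_{j-1}$ form $Y_j$;
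- for $j<k$, no particle of $P_j$ collides with a particle outside $P_j$ during step $j$.

**Lemma 2.** *For every measurable set $\mathcal A$ of sequences of length $k$,*
$$\mathbb P(\omega\text{ realizes some element of }\mathcal A)\le\lambda^{\otimes k}(\mathcal A).$$

*Proof.* By a union bound we may assume that the cardinalities $n_j=\#Y_j$ are fixed. Put $n=\sum n_j$. By listing each $Y_j$ in all possible orders, regard $\mathcal A$ as a subset of $\mathbb X^n$.

Define $\Psi(Y_1,\dots,Y_k)=Z_k$, where
$$Z_1=Y_1,\qquad Z_{j+1}=(T_\tau Z_j,\,Y_{j+1}).$$
The map $\Psi$ is a composition of hard-sphere flows, each acting on some of the coordinates. On its domain it is therefore injective and preserves $m^{\otimes n}$.

If $\omega$ realizes $(Y_1,\dots,Y_k)$, then by induction $Z_j$ lists the states of $P_j$ at time $t_{j-1}$. So on the event in the lemma, $T_{t_{k-1}}\omega$ contains at least $n_1!\cdots n_k!$ ordered $n$-tuples of distinct particles that belong to $\Psi(\mathcal A)$.

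The configuration $T_{t_{k-1}}\omega$ has law $\mathbb P$. By (3), the expected number of such tuples is at most
$$\mu^nm^{\otimes n}(\Psi(\mathcal A))\le\mu^nm^{\otimes n}(\mathcal A).$$
Divide by $n_1!\cdots n_k!$ to conclude. ∎

### 3.3 Histories and clouds

A *root* $R$ is either a single particle or an outgoing pair. Given $R$ and configurations $Y_1,Y_2,\dots$, define for each $S\subset R$
$$A_0^S=S,\qquad A_j^S=T_\tau(A_{j-1}^S\cup Y_j).\tag{6}$$
We call $(Y_1,\dots,Y_k)$ a *history from $R$* if, for every $j\le k$, the family $(A^S_{j-1})_{S\subset R}$ is defined and $Y_j$ is attached to it. Put
$$W_j=w(R)+w(Y_1)+\dots+w(Y_j).$$
Conservation of weight gives $w(A_j^S)\le W_j$.

Histories arise from the true dynamics as follows. Suppose that $\chi_R(\omega)=1$, and run the two or four systems $\omega\cup S$, $S\subset R$. By Alexander's theorem, (2) and (4), for almost every root (with respect to $m$ or $\sigma$) these systems are almost surely regular for all times. We consider only such roots.

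Define the *cloud* by $D_0=R$, and let $D_k$ consist of $D_{k-1}$ together with all particles joined to it by a chain of collisions during step $k$. Again, the links may come from any of the systems and in any order. The cloud has two properties.

- **(P1)** In each system, no particle of $D_k$ collides with a particle outside $D_k$ during step $k$.
- **(P2)** Each particle outside $D_k$ has the same trajectory on $[0,t_k]$ in all the systems.

The first holds by construction. The second follows by induction: the particles outside $D_k$ have the same states at time $t_{k-1}$ in all systems, and by (P1) they then move as if alone.

Let $Y_k$ be the set of states of $D_k\setminus D_{k-1}$ at time $t_{k-1}$. By (P2), it does not depend on the system. By (P1), the particles of $D_k$ present in the system $\omega\cup S$ move during step $k$ as the isolated configuration $A_{k-1}^S\cup Y_k$.

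Consequently, **$(Y_1,\dots,Y_k)$ is a history from $R$, and $\omega$ realizes it**, with $P_j=D_j\setminus R$. The weights $W_k$ are now random variables, and $\#D_k\le W_k$. We set $W_k=0$ when $\chi_R=0$.

**Proposition 3.** *For all $K\ge1$ and all real $n\ge w(R)$,*
$$\mathbb P(W_K>2^Kn)\le Ce^{-n/16}.$$
*In particular, $\mathbb E[W_K^2]^{1/2}\le C\,2^Kw(R)$.*

*Proof.* On this event, let $k\ge1$ be the first index with $W_k>2^kn$. Then $W_j\le2^jn$ for $j<k$, and $w(Y_k)>2^{k-1}n$.

By Lemma 2, the probability of a given value of $k$ is at most the $\lambda^{\otimes k}$-measure of the histories satisfying these inequalities. Integrate $Y_k,Y_{k-1},\dots,Y_1$ in this order, using (5) each time. This gives the bound
$$e^{-2^{k-1}n/4}\prod_{j=0}^{k-1}2e^{2^jn/16}\le2^ke^{-2^kn/16}.$$
Since $n\ge1$, the sum over $k\ge1$ is at most $Ce^{-n/16}$. Integrating this tail gives the moment bound. ∎

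## 4. Two clouds rarely meet

Let $R=(z_1,z_2)$ be an outgoing pair, and suppose that $\chi_R=1$. We split its cloud into two parts, starting from $D_0^1=\{z_1\}$ and $D_0^2=\{z_2\}$.

In step $k$, start with the graph on all particles that has no edges. Insert the collisions of that step, from all four systems, one at a time in chronological order, breaking ties by a fixed rule. At each stage, let $D^i$ be the union of the components that intersect $D^i_{k-1}$.

If the next edge would join $D^1$ to $D^2$, stop without inserting it. We then say that **the clouds meet**, at the time $s^*$ of that collision. Let $D_k^i$ be the value of $D^i$ when the step ends or the procedure stops.

The sets $D_k^1$ and $D_k^2$ are disjoint. If step $k$ is completed, their union is $D_k$. Let $Y_k^i\subset Y_k$ be the set of states of $D_k^i\setminus D_{k-1}^i$ at time $t_{k-1}$.

In each system, $D_k^i$ has no collision with outside particles during step $k$, or during $(t_{k-1},s^*)$ if the clouds meet in that step. It therefore moves as if alone during that time. Moreover, the inserted edges join each of its particles to $D^i_{k-1}$ within $D^i_k$. Induction on $k$ gives:

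- **(P3)** The sequence $(Y_1^i,\dots,Y_k^i)$ is a history from the single root $z_i$. In the system $\omega\cup S$, the motion of $D_k^i$ during step $k$, up to the meeting if there is one, is the motion computed from this history by (6), starting from $S\cap\{z_i\}$.

**Proposition 4.** *Let $p_K(R)$ be the probability that $\chi_R=1$ and the clouds meet by time $t_K$. For all $K\ge1$,*
$$\int p_K\,d\sigma\le C\,\varepsilon^{\,c\,4^{-K}}.$$

*Proof.* Fix $n\ge1$. Put $N=2^Kn$ and $\delta=\varepsilon^{1/3}$; for small $\varepsilon$ we have $\delta\le\tau$. We distinguish three cases.

**Case 1: $W_K>N$.** We have $\sigma(w(R)>n)\le Ce^{-n/16}$. Together with Proposition 3, this shows that the contribution is at most $Ce^{-n/16}$.

**Case 2: $s^*\le\delta$.** One of the two added particles must collide during $(0,\delta]$ in some system.

Suppose that one of them collides with a particle of $\omega$ in this interval. The particles of $\omega$ joined to $R$ by collisions in $(0,\delta]$ then form a nonempty configuration that is $\delta$-attached to the family $(S)_{S\subset R}$. By (3) and Lemma 1, this has probability at most $C\delta e^{w(R)/16}$.

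Otherwise, the two added particles move freely until they hit each other. Since they are outgoing, they must go around the torus to do so. This requires $\delta|v_1-v_2|\ge1-2\varepsilon$.

After integration against $\sigma$, the two possibilities contribute at most $C\delta$.

**Case 3: $W_K\le N$, and the clouds meet at a time $s^*>\delta$ in step $k\le K$.**

*Reduction to a product measure.* Write $H=(z;Y_1,\dots,Y_k)$ for a history together with its single root, and $w(H)$ for its total weight. For $y\in\mathbb T^d$, let $\Lambda_y$ be the measure $M(v)\,dv\,d\lambda^{\otimes k}$ restricted to histories with root $z=(y,v)$. Repeated use of (5) gives
$$\Lambda_y\{w(H)\le N'\}\le(2e^{N'/16})^k\le e^{kN'}\qquad(N'\ge1).\tag{7}$$

The *paths* of $H$ are the position trajectories, during step $k$, of the particles in the two isolated systems $A^S_{k-1}\cup Y_k$, $S\subset\{z\}$. There are at most $2w(H)$ paths, and their speeds are at most $w(H)$. Say that two histories *touch* if a path of one is within distance $\varepsilon$ of a path of the other at some common time $s\ge\delta$.

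By (P3), in Case 3 the configuration $\omega$ realizes a sequence $(Y_j^1\cup Y_j^2)_{j\le k}$ made of two touching histories $H^1,H^2$, each of weight at most $N$. Apply Lemma 2, then apply (1) in each of the $k$ variables, and drop the constraint $b>0$. The contribution of step $k$ is at most
$$\int dx\,d\nu\iint_{w(H^1),\,w(H^2)\le N}\mathbf 1\{H^1\text{ and }H^2\text{ touch}\}\;d\Lambda_x(H^1)\,d\Lambda_{x+\varepsilon\nu}(H^2).\tag{8}$$

*Boosting one history.* For $\xi\in\mathbb R^d$ with $|\xi|\le1$, define $H_\xi$ by replacing each state $(x,v)$ recorded at time $s$ with $(x+s\xi,v+\xi)$. Here the root is recorded at time $0$, and $Y_j$ at time $t_{j-1}$.

By Galilean invariance, $H\mapsto H_\xi$ is a bijection on histories, and it replaces each path $\gamma(s)$ with $\gamma(s)+s\xi$. It fixes the position of the root and preserves Lebesgue measure. Also $w(H_{\pm\xi})\le3w(H)$.

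Suppose that $w(H_\xi)\le N$. Then $w(H)\le3N$, so the product of the Maxwellians at $H_\xi$ is at most $e^{2N}$ times the product at $H$. Substitute $H^2=H_\xi$ in (8) and average over $\xi$. The inner double integral is at most
$$Ce^{2N}\iint_{w(H^1)\le N,\ w(H)\le3N}\big|\{\xi:\ |\xi|\le1,\ H^1\text{ and }H_\xi\text{ touch}\}\big|\;d\Lambda_x(H^1)\,d\Lambda_{x+\varepsilon\nu}(H).\tag{9}$$

*Few boosts produce a contact.* Fix a path $\gamma_1$ of $H^1$ and a path $\gamma$ of $H$. There are at most $12N^2$ choices. The times $s\ge\delta$ at which both paths are defined form an interval of length at most $1$. Choose an $\varepsilon$-dense subset of this interval with at most $2/\varepsilon$ points.

If $\gamma_1(s)$ and $\gamma(s)+s\xi$ come within distance $\varepsilon$ in this interval, then at one of the chosen times
$$\operatorname{dist}_{\mathbb T^d}\big(s\xi,\ \gamma_1(s)-\gamma(s)\big)\le6N\varepsilon .$$
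The ball of radius $s$ in $\mathbb R^d$ is covered by at most $(2s+1)^d$ unit cubes. So for fixed $s\ge\delta$, the vectors $|\xi|\le1$ satisfying this condition have volume at most
$$Cs^{-d}(2s+1)^d(N\varepsilon)^d\le C(N\varepsilon/\delta)^d .$$
Summing over times and pairs of paths, and using $d\ge2$, we bound the integrand of (9) by
$$CN^{d+2}\varepsilon^{d-1}\delta^{-d}=CN^{d+2}\varepsilon^{2d/3-1}\le CN^{d+2}\varepsilon^{1/3}.$$
By (7), the total contribution of Case 3, summed over $k\le K$, is at most
$$CKN^{d+2}e^{2N+4KN}\varepsilon^{1/3}\le Ce^{7KN}\varepsilon^{1/3}.$$

**Conclusion.** The three cases give
$$\int p_K\,d\sigma\le Ce^{-n/16}+C\varepsilon^{1/3}e^{7K2^Kn}.$$
Since $\sigma$ is finite, this also holds for $0<n<1$. Choose $n=|\log\varepsilon|/(42K2^K)$. The second term becomes $C\varepsilon^{1/6}$, and the first is at most $C\varepsilon^{c4^{-K}}$ because $K2^K\le4^K$. ∎

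## 5. Proof of the theorem

Write $F_t=F_t^h$. For a particle $z$ and an outgoing pair $R$, define
$$u_t(z)=\mathbb E\big[\chi_zF_t(\omega\cup z)\big],\qquad u_t^{(2)}(R)=\mathbb E\big[\chi_RF_t(\omega\cup R)\big].$$
We use $u^{(2)}$ only for bounded $h$. By invariance and (3), $F_t$ is square integrable, $\mathbb EF_t=0$ and $\mathbb E|F_t|\le2\mu\|h\|$. Formula (2) then gives
$$\operatorname{Cov}_\varepsilon(t,g,h)=\langle g,u_t\rangle,\qquad u_t(z)=\mathbb E[\chi_z\Delta_zF_t]+\mathbb E[\chi_zF_t].\tag{10}$$
The last term is the effect of the hole needed to insert the particle. We first show that such terms are negligible.

### 5.1 Excluded volume

**Lemma 5.** *Let $F$ be integrable with $\mathbb EF=0$, and put*
$$\phi(y)=\int\mathbb E\big[\chi_{(y,v)}|\Delta_{(y,v)}F|\big]M(v)\,dv.$$
*For every $x\in\mathbb T^d$ and every Borel set $B\subset B(x,2\varepsilon)$,*
$$|\mathbb E[\chi_BF]|\le C\mu\int_{B(x,(d+2)\varepsilon)}\phi(y)\,dy+C\varepsilon^d\,\mathbb E|F|.$$

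*Proof.* Let $r_j$ be the supremum of $|\mathbb E[\chi_BF]|$ over Borel sets $B\subset B(x,j\varepsilon)$.

Order the points of $\mathbb T^d$ by their first coordinate in $[0,1)$, and let $B_y$ be the part of $B$ strictly before $y$. If $B$ contains particles, then almost surely exactly one of them comes first. Thus
$$1-\chi_B=\sum_{(y,v)\in\omega}\mathbf 1_B(y)\,\chi_{B_y}.$$
Using $\mathbb EF=0$ and (2), with $z=(y,v)$, we get
$$\mathbb E[\chi_BF]=-\mu\int_{y\in B}\mathbb E\big[\chi_z\chi_{B_y}(\Delta_zF+F)\big]\,dm(z).$$
If $B\subset B(x,j\varepsilon)$, then $\chi_z\chi_{B_y}=\chi_{B'}$ for a set $B'\subset B(x,(j+1)\varepsilon)$. Therefore
$$r_j\le\mu\int_{B(x,j\varepsilon)}\phi+Cj^d\varepsilon\,r_{j+1}.$$
Apply this for $j=2,\dots,d+1$, and use $r_{d+2}\le\mathbb E|F|$. ∎

First apply the lemma to $F_0$, for any $h\in L^2_M$. Here $\Delta_zF_0=h(z)$, so $\|\phi\|_{L^2(\mathbb T^d)}\le\|h\|$. By (10), Young's convolution inequality and $\mathbb P(\chi_z=0)\le C\varepsilon$,
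$$\|u_0-h\|\le C\varepsilon\|h\|.\tag{11}$$
In particular, $\mathbb E[\zeta_0^\varepsilon(h)^2]=\langle h,u_0\rangle\le C\|h\|^2$. Invariance and the Cauchy–Schwarz inequality now give, for all $t\ge0$,
$$|\operatorname{Cov}_\varepsilon(t,g,h)|\le C\|g\|\|h\|,\qquad\|u_t\|\le C\|h\|.\tag{12}$$

### 5.2 The two responses add

Let $h$ be as in part (b). Fix $K\ge1$ and $0\le s\le t_K$.

By (P2), particles outside the cloud cancel in $\Delta_zF_s$. Hence $\chi_z|\Delta_zF_s|\le2W_K$, where the root is $z$. Proposition 3 and then Lemma 5 give
$$\mathbb E\big[\chi_z|\Delta_zF_s|^2\big]^{1/2}\le C2^Kw(z),\qquad|\mathbb E[\chi_BF_s]|\le C2^K\varepsilon,\tag{13}$$
for every Borel set $B$ contained in a ball of radius $2\varepsilon$.

These bounds use only $|h|\le1$. By (10) and linearity, $|u_s(z)|\le C2^Kw(z)\sup|h|$ for every bounded $h$. By translation invariance, $u_s(x+y,v)-u_s(x,v)$ is the function $u_s$ associated with the observable $h(x+y,v)-h(x,v)$. For our Lipschitz $h$, this gives
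$$|u_s(x+y,v)-u_s(x,v)|\le C2^K(1+|v|^2)\,|y|.\tag{14}$$

Now let $R=(z_1,z_2)$ be an outgoing pair, and abbreviate $\chi_i=\chi_{z_i}$ and $\Delta_i=\Delta_{z_i}$. Suppose that the clouds do not meet by time $t_K$. By (P2) and (P3), $F_s(\omega\cup S)$ is then a function of $S\cap\{z_1\}$ plus a function of $S\cap\{z_2\}$. So $\Delta_1\Delta_2F_s=0$. In all cases, (P2) gives $|\Delta_1\Delta_2F_s|\le4W_K$ on $\{\chi_R=1\}$. By Cauchy–Schwarz and Proposition 3,
$$\mathbb E\big[\chi_1\chi_2|\Delta_1\Delta_2F_s|\big]\le C2^Kw(R)\,p_K(R)^{1/2}.\tag{15}$$

Expanding $F_s(\omega\cup R)=F_s+\Delta_1F_s+\Delta_2F_s+\Delta_1\Delta_2F_s$ and using (10), we obtain
$$\begin{aligned}u_s^{(2)}(R)-u_s(z_1)-u_s(z_2)={}&\mathbb E[\chi_1\chi_2\Delta_1\Delta_2F_s]+\mathbb E[(\chi_1\chi_2-\chi_1-\chi_2)F_s]\\&-\mathbb E[(1-\chi_2)\chi_1\Delta_1F_s]-\mathbb E[(1-\chi_1)\chi_2\Delta_2F_s].\end{aligned}$$
The first term is bounded by (15), and the second by (13). The last two are at most $C2^Kw(R)\varepsilon^{1/2}$ in absolute value, by (13), Cauchy–Schwarz and $\mathbb P(\chi_i=0)\le C\varepsilon$. Finally, (14) lets us move $z_2$ from $x+\varepsilon\nu$ to $x$. We conclude that
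$$\begin{gathered}u^{(2)}_s(R)=u_s(x,v_1)+u_s(x,v_2)+e_s(R),\\|e_s(R)|\le C2^Kw(R)\big(p_K(R)+\varepsilon\big)^{1/2}.\end{gathered}\tag{16}$$

### 5.3 The first BBGKY equation closes

Let $g\in C_c^1(\mathbb X)$ and $t\le t_K$. Along a regular trajectory,
$$\sum_{z\in T_t\omega}g(z)-\sum_{z\in\omega}g(z)=\int_0^t\sum_{z\in T_s\omega}v\cdot\nabla_xg(z)\,ds+\sum_{(s,R)}\big[g(x,v_1)-g(x,v_1')\big].$$
The last sum is the one in (4). Since $R$ is outgoing, $v_1'$ is the velocity of its first particle before the collision.

Multiply by $\mu^{-1}F_t(\omega)=\mu^{-1}F_{t-s}(T_s\omega)$ and take expectations, using invariance, (2) and (4). All terms are integrable because $|F_t|\le\#\omega+\mu$. The left side becomes $\langle g,u_0\rangle-\langle g,u_t\rangle$. After replacing $s$ by $t-s$, we obtain
$$\langle g,u_t\rangle=\langle g,u_0\rangle+\int_0^t\Big(\langle-v\cdot\nabla_xg,u_s\rangle+\int b\,\big[g(x,v_1')-g(x,v_1)\big]\,u_s^{(2)}\,d\sigma\Big)ds .$$

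The symmetry $(v_1,v_2,\nu)\mapsto(v_2,v_1,-\nu)$ preserves $b\,d\sigma$ and exchanges $v_1'$ and $v_2'$. Therefore
$$\int b\,\big[g(x,v_1')-g(x,v_1)\big]\big[u_s(x,v_1)+u_s(x,v_2)\big]\,d\sigma=\langle Lg,u_s\rangle.$$
Inserting (16) gives
$$\langle g,u_t\rangle=\langle g,u_0\rangle+\int_0^t\big(\langle\mathcal Lg,u_s\rangle+\rho_s(g)\big)\,ds,\tag{17}$$
where
$$\rho_s(g)=\int b\,\big[g(x,v_1')-g(x,v_1)\big]\,e_s\,d\sigma .$$

For fixed $\nu$, the collision map preserves $M(v_1)M(v_2)\,dv_1\,dv_2$. So the bracket has norm at most $C\|g\|$ in $L^2(\sigma)$. Moreover $b^2\le2w(R)$, $p_K\le1$, and $\int w^6\,d\sigma\le C$. Two applications of Cauchy–Schwarz, followed by Proposition 4, give
$$|\rho_s(g)|\le C2^K\|g\|\Big(\int w^3\,(p_K+\varepsilon)\,d\sigma\Big)^{1/2}\le C2^K\varepsilon^{\,c\,4^{-K}}\|g\|.\tag{18}$$
This bound holds for every $g\in L^2_M$.

### 5.4 Conclusion

Since $C^1_c(\mathbb X)$ is a core, (12) and (18) extend (17) to every $g$ in the domain of $\mathcal L$.

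Fix $t\ge0$, and take $K=\lfloor t/\tau\rfloor+1$. For $g$ in the domain of $\mathcal L^2$, the curve $g_s=e^{(t-s)\mathcal L}g$ is $C^1$ in the graph norm of $\mathcal L$. By (17) and the product rule, $s\mapsto\langle g_s,u_s\rangle$ is Lipschitz on $[0,t]$, with derivative $\rho_s(g_s)$ almost everywhere. Hence
$$\operatorname{Cov}_\varepsilon(t,g,h)-\langle e^{t\mathcal L}g,h\rangle=\langle e^{t\mathcal L}g,u_0-h\rangle+\int_0^t\rho_s(g_s)\,ds .$$
We have $\|g_s\|\le\|g\|$ and $t\le2^K$. By (11) and (18), the right side is at most
$$C\,4^K\varepsilon^{\,c\,4^{-K}}\|g\|$$
in absolute value. By density and (12), this bound holds for all $g\in L^2_M$. Since $4^K\le4\cdot4^{t/\tau}$, part (b) follows for $C_0$ large enough.

For part (a), take $c_0=1/(2C_0)$. If $t\le c_0\log|\log\varepsilon|$, then $\Gamma\le C_0|\log\varepsilon|^{1/2}$, and so
$$\Gamma\varepsilon^{1/\Gamma}\le C_0|\log\varepsilon|^{1/2}\exp\big(-|\log\varepsilon|^{1/2}/C_0\big)\longrightarrow0 .$$
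This proves (a) for $h\in C_c^1(\mathbb X)$. Such functions are dense in $L^2_M$. By (12) and the contraction property, both bilinear forms in (a) are bounded uniformly in $t$ and $\varepsilon$. Thus (a) holds for all $g,h\in L^2_M$. ∎

## Appendix: two classical facts

**The flux formula (4).** Let $\Sigma_a$ be the set of admissible configurations with a marked outgoing pair, no other contact, and no collision during $(0,a]$. Suppose first that $f\ge0$ is supported on times $s\in(t'-a,t']\cap(0,t]$ and on marked configurations in $\Sigma_a$.

For each collision that contributes to the sum, $T_{t'}\omega$ is obtained from $T_s\omega$ by free transport. The sum is therefore a sum over ordered pairs of particles of $T_{t'}\omega$, which has law $\mathbb P$. Apply (2) twice, and write the relative position of the pair at time $t'$ as
$$x_2-x_1=\varepsilon\nu+(t'-s)(v_2-v_1),\qquad dx_2=\varepsilon^{d-1}\,b\,d\nu\,ds.$$
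Transport the remaining positions freely back to time $s$; this preserves Lebesgue measure. Since $\mu^2\varepsilon^{d-1}=\mu$, we obtain (4) for such $f$. To treat general $f$, sum over a partition of $(0,t]$ and let $a\downarrow0$, using monotone convergence.

**The semigroup** (compare [8, Chapter 7] for $d=3$). Write $L=-\ell(v)+L_1$, where $\ell(v_1)=\int b_+M(v_2)\,dv_2\,d\nu$ is smooth and nonnegative. We check that $L_1$ is bounded. The variable $x$ plays no role here.

For fixed $\nu$, write $v_1=\alpha\nu+p$ and $v_2=\beta\nu+q$, with $p,q\perp\nu$. Under $M\otimes M$, the variables $\alpha,\beta,p,q$ are independent Gaussians, and
$$v_1'=\beta\nu+p,\qquad v_2'=\alpha\nu+q,\qquad|b|\le[\alpha][\beta],\quad\text{where }[y]=(1+|y|^2)^{1/2}.$$
The form $\langle f,L_1g\rangle$ has three terms, containing $g(v_1')$, $g(v_2)$ and $g(v_2')$.

For the first two, apply Cauchy–Schwarz to the factors $[\beta]f$ and $[\alpha]g$. Since $f(v_1)$ does not depend on $\beta$, and $g(v_1')$ and $g(v_2)$ do not depend on $\alpha$, these terms are at most $C\|f\|\|g\|$.

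For the third, apply Cauchy–Schwarz with weight $[\alpha][\beta]$ to the factors $f\,[q]/[p]$ and $g\,[p]/[q]$. This gives the same bound, because for every $v_1$,
$$\int_{\mathbb S^{d-1}}\frac{[\alpha]}{[p]^2}\,d\nu\le C[v_1]\int_0^\pi\frac{d\vartheta}{1+|v_1|^2\sin^2\vartheta}=C\pi .$$

The strongly continuous semigroup $g\mapsto e^{-t\ell(v)}g(x-tv,v)$ leaves the dense subspace $C^1_c(\mathbb X)$ invariant. This subspace is therefore a core for its generator $-v\cdot\nabla_x-\ell$. Adding the bounded operator $L_1$ shows that $\mathcal L$ is a generator with the same core. On this core, the collision symmetries give
$$\langle g,\mathcal Lg\rangle=-\frac14\int b\,\big[g(x,v_1')+g(x,v_2')-g(x,v_1)-g(x,v_2)\big]^2\,d\sigma\le0,$$
so the semigroup is contractive.
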